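\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\mfM}{\mathfrak{M}}
\DeclareMathOperator{\rk}{ncrk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}

\title[Weak approximation for intersections of quadrics]
{Weak approximation for intersections of quadrics in the Tsen--Lang range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a global function field and let $X$ be a smooth complete intersection of $r$ quadrics in $n$ variables over $K$. The Tsen--Lang theorem gives a rational point when $n>4r$. We prove the following under the same inequality, with one more variable in characteristic $2$. (1) $X$ satisfies weak approximation at all places. (2) The number of points of given height obeys the expected asymptotic formula, with a power saving. (3) Under a rank condition, the Hasse principle, weak approximation and strong approximation hold for the nonsingular solutions of possibly singular systems. There is no condition on the size of the constant field, on the genus, or on the reduction of $X$.
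\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $B$ be a smooth projective geometrically connected curve over $\FF_q$ and let $K=\FF_q(B)$. A smooth $K$-variety $X$ satisfies \emph{weak approximation} if $X(K)$ is dense in $\prod_{\nu\in S}X(K_\nu)$ for every finite set $S$ of places. A complete intersection of degrees $d_1,\dots,d_r$ in $n$ variables has a $K$-point as soon as $n>\sum d_i^2$ \cite{Lang}. We call this the \emph{Tsen--Lang range}. The proof says nothing about where the point lies, and one would like to know that a smooth complete intersection in this range satisfies weak approximation.

Geometric methods answer this for a few types. Tian and Zhang \cite{TZ} treat cubic hypersurfaces of dimension at least $10$ in characteristic at least $7$. They also treat places of good reduction with large residue field, for cubic hypersurfaces and quartic del Pezzo surfaces with a rational point. Tian \cite{Tian} treats intersections of two quadrics in at least $6$ variables, for $q$ odd.

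For an arbitrary number $r$ of quadrics the known results come from the circle method. Birch's theorem \cite{Birch}, carried over to $\FF_q(t)$ by Lee \cite{Lee} for $q$ odd, needs $n\ge 2r^2+3r$. Over $\mathbb{Q}$, Rydin Myerson \cite{RM} lowered this to $n\geq 9r$. Vishe \cite{Vishe} proved the asymptotic formula for two quadrics over $\FF_q(t)$ when $n\geq 9$ and $q$ is odd. For a single form of degree $d$, Hase-Liu \cite{HL} recently reached $n>2d(d-1)$, provided that $q$ is large in terms of $d$. We reach the Tsen--Lang range for every $r$, with no lower bound on $q$.

\begin{thm}\label{thm:wa}
Let $X\subset\PP^{n-1}_K$ be a smooth complete intersection of $r$ quadrics. Assume that $n\geq 4r+1$ if $q$ is odd, and that $n\geq 4r+2$ if $q$ is even. Then $X(K)$ is nonempty and $X$ satisfies weak approximation.
\end{thm}

The statement is false for $n=4r$. Indeed, take $r$ copies, in disjoint variables, of a quaternary form which is anisotropic over some $K_\nu$. A small $\nu$-adic perturbation of this system defines a smooth $X$ with $X(K_\nu)=\emptyset$.

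The proof also counts points. The height of a point of $\PP^{n-1}(K)$ is $q^e$, where $e$ is the degree of the corresponding map $B\to\PP^{n-1}$.

\begin{thm}\label{thm:count}
Let $X$ be as in Theorem \ref{thm:wa}. There is $\delta>0$ such that the number of points of $X(K)$ of height $q^e$ is
\[
\frac{h_B\,\sigma_X}{(q-1)\,\zeta_B(n-2r)}\;q^{(n-2r)e}\bigl(1+O(q^{-\delta e})\bigr).
\]
Here $h_B$ and $\zeta_B$ are the class number and the zeta function of $B$, and $\sigma_X>0$ is the product of local densities defined in Section \ref{sec:count}.
\end{thm}

Smoothness enters only through a condition of linear algebra. Let $Q=(Q_1,\dots,Q_r)$ be quadratic forms in $n$ variables over $K$. Put $Q_\alpha=\sum\alpha_iQ_i$, and let $M_\alpha$ be the symmetric matrix with
\[
Q_\alpha(x+y)-Q_\alpha(x)-Q_\alpha(y)=x\cdot M_\alpha y .
\]
For subspaces $A\subset\bar K^r$ and $E\subset \bar K^n$ write $M_AE=\sum_{\alpha\in A}M_\alpha E$, and set
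\[
\rk(A)=\min_E\,\bigl(n-\dim E+\dim M_AE\bigr).
\]
This is the noncommutative rank of the space of matrices $M_A$, see \cite{FR}. It is at least the rank of any matrix in the space. The condition is
\begin{equation}\label{eq:R}
\rk(A)>4\dim A\qquad\text{for every nonzero subspace }A\subset\bar K^r .
\end{equation}
It holds, for example, if $\rank M_\alpha>4r$ for all nonzero $\alpha\in\bar K^r$. We call a vector \emph{nonsingular} if the differential of $Q$ has rank $r$ there.

\begin{thm}\label{thm:general}
Let $Q$ satisfy \eqref{eq:R}, in any characteristic.
\begin{enumerate}
\item The variety of nonsingular zeros of $Q$ in $\PP^{n-1}$ satisfies the Hasse principle and weak approximation.
\item Let $b\in K^r$, and let $\nu_0$ be a place at which $Q$ has a nonsingular zero. For $\nu\neq\nu_0$ let $z_\nu\in K_\nu^n$ be a nonsingular solution of $Q=b$, integral for almost all $\nu$. Then $(z_\nu)_{\nu\ne\nu_0}$ is a limit, in the adelic topology, of solutions of $Q=b$ in $K^n$.
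\end{enumerate}
\end{thm}

These results fall short of what is conjectured. Weak approximation is expected for all smooth Fano complete intersections of dimension at least $3$. Our estimates bound exponential sums in absolute value and cannot go below $4r+1$ variables, and they say nothing about forms of higher degree. For $q$ even and $n=4r+1$, the proof of Theorem \ref{thm:wa} works unless $\rk(\bar K^r)=4r$. We leave that case open.

We use the circle method in the adelic form of Weil and Igusa \cite{Igusa}. The size of a quadratic exponential sum is controlled by the instability of a lattice of rank $2n$ which depends on the frequency $\alpha$. The idea of averaging this instability with the height inequalities of Eskin, Margulis and Mozes \cite{EMM} is due to G\"otze and Margulis, who applied it to one real form in five or more variables \cite{BGHM}. Our potential function is a version of those used for random walks in \cite{EM,BQ}. We expand $\alpha$ in digits at an auxiliary place $\nu$, so that the lattice performs a random walk. One step of the walk is a problem about determinantal varieties over the residue field of $\nu$, and a tangent space computation solves it with the sharp exponent. Each step loses a constant factor. This loss is harmless because $\nu$ may have arbitrarily large degree, and for this reason $q$ need not be large.

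\section{Preliminaries}

We fix notation and collect what we need about heights and ranks.

\subsection{Adeles and heights}
For a place $\nu$, let $\OO_\nu\subset K_\nu$ be the ring of integers and $q_\nu$ the size of its residue field. A uniformizer has absolute value $q_\nu^{-1}$, and $\|\cdot\|_\nu$ is the maximum norm on vectors and matrices. Let $\Ad$ be the ring of adeles and $\hO=\prod_\nu\OO_\nu$. For an idele $t$ put $|t|=\prod_\nu|t_\nu|_\nu$.

Fix a nontrivial character $\psi=\prod\psi_\nu$ of $\Ad/K$, and normalize Haar measure by $\vol(\Ad/K)=1$. A \emph{test function} is a locally constant function with compact support. For a test function $f$ on $\Ad^n$, the Poisson formula reads
\begin{equation}\label{eq:poisson}
\sum_{x\in K^n}f(x/t)=|t|^n\sum_{y\in K^n}\hat f(ty),\qquad \hat f(\eta)=\int_{\Ad^n} f(z)\psi(z\cdot\eta)\,dz .
\end{equation}

\begin{defn}
Let $g\in\GL_{2n}(\Ad)$, and let $W\subset K^{2n}$ be a subspace with basis $w_1,\dots,w_i$. Put
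\[
H(g,W)=\prod_\nu\|g_\nu w_1\wedge\dots\wedge g_\nu w_i\|_\nu,\qquad m(g)=\max_W H(g,W)^{-1},
\]
with the convention $H(g,0)=1$.
\end{defn}

By the product formula, $H(g,W)$ is independent of the basis, and $H(1,W)\geq1$. Multiplying $g$ on the left by an element of a fixed compact set changes all heights by a bounded factor. Since heights are integral powers of $q$, the maximum $m(g)$ exists. It is unchanged when $g$ is multiplied on the left by $\GL_{2n}(\hO)$ or on the right by $\GL_{2n}(K)$. The next two lemmas are standard.

\begin{lem}\label{lem:submod}
$H(g,W\cap W')\,H(g,W+W')\le H(g,W)\,H(g,W')$.
\end{lem}

\begin{proof}
Choose a basis of $W\cap W'$ and extend it to bases of $W$ and $W'$. At a place $\nu$, apply $g_\nu$, and let $e,f,f'$ be the exterior products of the common basis and of the two complements. We need $\|e\|\,\|e\wedge f\wedge f'\|\le\|e\wedge f\|\,\|e\wedge f'\|$. In the quotient by the span of $e$, with the quotient norm, this is the inequality $\|f\wedge f'\|\le\|f\|\,\|f'\|$.
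\end{proof}

\begin{lem}\label{lem:points}
If $\Omega\subset\Ad^{2n}$ is compact, then $\#\{z\in K^{2n}: gz\in\Omega\}\ll_\Omega m(g)$.
\end{lem}

\begin{proof}
Let $Z$ be the set in question and $W$ its span. Choose a basis $z_1,\dots,z_i$ of $W$ inside $Z$, and use it to identify $W\otimes\Ad$ with $\Ad^i$. Let $\mathcal{F}\subset \Ad$ be a compact open fundamental domain for $K$ containing $0$. The sets $z+\mathcal{F}^i$, for $z\in Z$, are disjoint and have volume $1$. Their images under $g$ lie in the sum of $\Omega$ and $2n$ copies of $\mathcal{F}\Omega$. This sum is contained in $s\hO^{2n}$ for an idele $s$ depending only on $\Omega$. By the theory of elementary divisors, the preimage of $s\hO^{2n}$ in $\Ad^i$ has volume $(|s|\vol\hO)^i/H(g,W)$.
\end{proof}

\subsection{Ranks}
We use the following fact twice.

\begin{lem}\label{lem:tangent}
Over an algebraically closed field, let $L(a)=L_0+L_1(a)$ be a matrix, with $L_1$ linear in $a$. Let $T$ be a reduced subvariety of affine space, and let $a\in T$ be a point where the rank of $L$ is maximal on $T$. Then $L_1(\beta)$ maps the kernel of $L(a)$ into its image, for every Zariski tangent vector $\beta$ of $T$ at $a$.
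\end{lem}

\begin{proof}
Choose bases in which $L(a)=\left(\begin{smallmatrix}I_\rho&0\\0&0\end{smallmatrix}\right)$. The minors of size $\rho+1$ which contain the block $I_\rho$ vanish on $T$. Their derivatives along $\beta$ are the entries of the lower right block of $L_1(\beta)$.
\end{proof}

\begin{lem}\label{lem:smooth}
Suppose that $Q$ defines a smooth complete intersection $X\subset\PP^{n-1}$ and that $n>2r$. Let $A\subset\bar K^r$ have dimension $a\geq1$. Then $\rk(A)\geq n-r+a-1$. If $q$ is odd, then $\rk(A)\geq n-r+a$. In particular, \eqref{eq:R} holds under the hypotheses of Theorem \ref{thm:wa}.
\end{lem}

\begin{proof}
We work over $\bar K$. Smoothness means that $M_\alpha x\neq0$ whenever $\alpha\ne0$ and $[x]\in X$. Write $\rk(A)=n-k$, and choose $E$ with $\dim E-\dim M_AE=k$.

Put $E'=(M_AE)^\perp$, $U=E\cap E'$ and $U'=E+E'$. Then $\dim U+\dim U'=n+k$. Since the $M_\alpha$ are symmetric, $M_AU'\subset U^\perp$. We have $\dim U'\geq n/2>r$, so $Y=X\cap\PP(U')$ is nonempty, of dimension at least $\dim U'-1-r$. On $\PP(A)\times Y$, the condition $M_\alpha x=0$ consists of $n-\dim U$ equations of bidegree $(1,1)$. These are sections of an ample line bundle and have no common zero. Therefore
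\[
(a-1)+(\dim U'-1-r)<n-\dim U,
\]
that is, $k\le r-a+1$.

Now let $q$ be odd. Choose $\alpha\in A\setminus\{0\}$ with $M_\alpha$ of maximal rank, and let $N=\ker M_\alpha$. Then $\dim N\geq k$. Lemma \ref{lem:tangent} gives $M_\beta N\subset N^\perp$ for $\beta\in A$, so $Q_\beta$ vanishes on $N$. Hence $X\cap\PP(N)$ is cut out of $\PP(N)$ by $r-a$ equations. It is empty by smoothness, so $k\le r-a$.

Under the hypotheses of Theorem \ref{thm:wa}, both cases give $\rk(A)>3r+a\geq4a$.
\end{proof}

\section{Proof of Theorem \ref{thm:wa}}

In this section $Q$ is any system satisfying \eqref{eq:R}. Put
\[
\theta=\max_{A\neq0}\frac{2\dim A}{\rk(A)}<\frac12 .
\]
Note that \eqref{eq:R} makes the map $\alpha\mapsto M_\alpha$ injective. For an idele $t$ and $\alpha\in\Ad^r$, define $g(t,\alpha)\in\GL_{2n}(\Ad)$ by
\[
g(t,\alpha)(x,y)=\bigl(x/t,\ t(y+M_\alpha x)\bigr),
\]
and put $m(t,\alpha)=m(g(t,\alpha))$. This is a locally constant function of $\alpha\in(\Ad/K)^r$. Implied constants may depend on $K$, $Q$, $\psi$, on exponents such as $\varepsilon$ and $\delta$, and on the test function under consideration. They never depend on $t$.

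\subsection{The random walk}
We begin with the estimate which governs one step.

\begin{lem}\label{lem:step}
The following holds for all but finitely many places $\nu$, with residue field $F$. Let $P,P'$ be $n\times i$ matrices over $F$ such that $\binom{P}{P'}$ has rank $i$. For $a\in F^r$ put
\[
s(a)=\frac i2-\rank(P'+M_aP).
\]
Then $|s(a)|\le n/2$, and
\[
\sum_{a\in F^r}q_\nu^{\theta s(a)}\le (n+1)\,n^r\,q_\nu^{\theta n/2}.
\]
\end{lem}

\begin{proof}
Consider triples of subspaces $(A,E,E_1)$ with $M_AE\subset E_1$ and
\[
2\dim A>\theta\,(n-\dim E+\dim E_1).
\]
They form a projective scheme over the open subset of $B$ where $Q$ is integral, and its generic fiber is empty. So for almost all $\nu$ the reduction of $Q$ satisfies $2\dim A\le\theta\rk(A)$ for every subspace $A\subset\bar F^r$. Fix such a place.

Write $L(a)=P'+M_aP$. The map $P$ is injective on $\ker L(a)$. Hence the rank of $L(a)$ lies between $\max(0,i-n)$ and $\min(i,n)$, which gives $|s(a)|\le n/2$.

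For $0\le\rho\le n$, let $T_\rho\subset\bar F^r$ be the locus where $\rank L(a)\le\rho$. Let $T$ be an irreducible component of $T_\rho$. Let $a\in T$ be a point where the rank takes its largest value $\rho'$ on $T$, and let $A$ be the tangent space of $T$ at $a$. The space $E=P(\ker L(a))$ has dimension $i-\rho'$. By Lemma \ref{lem:tangent}, $M_AE$ lies in the image of $L(a)$, which has dimension $\rho'$. Thus $\rk(A)\le n-i+2\rho$, and so
\[
\dim T\le\dim A\le\frac\theta2\,(n-i+2\rho).
\]
The set $T_\rho$ is defined by polynomials of degree at most $n$. By B\'ezout's theorem, the degrees of its components add up to at most $n^r$. An irreducible affine variety $T$ has at most $\deg T\cdot q_\nu^{\dim T}$ points with coordinates in $F$. The points $a$ with $\rank L(a)=\rho$ therefore contribute at most
\[
n^r\,q_\nu^{\theta(n-i+2\rho)/2}\,q_\nu^{\theta(i/2-\rho)}=n^r\,q_\nu^{\theta n/2}
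\]
to the sum. Adding over $\rho$ proves the lemma.
\end{proof}

The next proposition is the main point of the paper.

\begin{prop}\label{prop:moment}
For every $\varepsilon>0$ and every idele $t$ with $|t|\geq1$,
\[
\int_{(\Ad/K)^r}m(t,\alpha)^\theta\,d\alpha\ll|t|^{\theta n-2r+\varepsilon}.
\]
\end{prop}

\begin{proof}
Put $C=(2n+1)(n+1)n^r$. Choose a place $\nu$ as in Lemma \ref{lem:step} with $q_\nu^\varepsilon\geq C^2$, and let $\pi$ be a uniformizer at $\nu$. We regard $\GL_{2n}(K_\nu)$ as a subgroup of $\GL_{2n}(\Ad)$. Logarithms are to the base $q_\nu$.

\smallskip
\emph{Step 1: a potential.} Define
\[
\varphi(g,W)=-\log H(g,W)+\frac{\dim W}{2n}\log|\det g|+(n+1)(\dim W)^2,
\]
and let $\varphi(g)$ be the maximum of $\varphi(g,W)$ over all $W$. These numbers are unchanged when $g$ is multiplied by a scalar idele, or on the left by an element of $\GL_{2n}(\hO)$. If $|\det g|=1$, then $m(g)\le q_\nu^{\varphi(g)}$.

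Let $\mathcal{W}(g)$ be the set of subspaces $W$ with $\varphi(g,W)\geq\varphi(g)-n$. We claim that it is a chain. Suppose that $W,W'\in\mathcal{W}(g)$ and that neither contains the other. Let $j,j'\geq1$ be the codimensions of $W\cap W'$ in $W$ and in $W'$. Then
\[
(\dim W\cap W')^2+(\dim(W+W'))^2-(\dim W)^2-(\dim W')^2=2jj'\geq2 .
\]
Together with Lemma \ref{lem:submod}, this gives
\[
\varphi(g,W\cap W')+\varphi(g,W+W')\geq\varphi(g,W)+\varphi(g,W')+2(n+1)>2\varphi(g),
\]
which is impossible. So $\mathcal{W}(g)$ is a chain and has at most $2n+1$ elements.

\smallskip
\emph{Step 2: one step of the walk.} Define elements of $\GL_{2n}(K_\nu)$ by
\[
u(a)(x,y)=(x,y+M_ax),\qquad d(x,y)=(x,\pi^{-1}y).
\]
Let $\Sigma\subset\OO_\nu^r$ be a set of representatives modulo $\pi$.

Fix $g$ and a subspace $W$ of dimension $i$. Let the columns of $\binom{P}{P'}$ be an $\OO_\nu$-basis of $g_\nu(W\otimes K_\nu)\cap\OO_\nu^{2n}$. They are independent modulo $\pi$. For $a\in\Sigma$, let $\rho$ be the rank of $P'+M_aP$ modulo $\pi$. After a change of $\OO_\nu$-basis, the last $i-\rho$ columns of $P'+M_aP$ are divisible by $\pi$. Apply $du(a)$, and multiply the first $\rho$ columns by $\pi$. The resulting columns are integral and independent modulo $\pi$. Hence
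\[
H(du(a)g,W)=q_\nu^{\rho}\,H(g,W).
\]
Since $|\det d|=q_\nu^n$, we obtain
\[
\varphi(du(a)g,W)=\varphi(g,W)+s_W(a),
\]
where $s_W(a)=i/2-\rho$ is a function of the kind considered in Lemma \ref{lem:step}.

In particular, one step changes each $\varphi(\cdot,W)$ by at most $n/2$. So a subspace which attains $\varphi(du(a)g)$ belongs to $\mathcal{W}(g)$, and
\[
q_\nu^{\theta\varphi(du(a)g)}\le q_\nu^{\theta\varphi(g)}\sum_{W\in\mathcal{W}(g)}q_\nu^{\theta s_W(a)} .
\]
By Step 1 and Lemma \ref{lem:step}, for every $g\in\GL_{2n}(\Ad)$ we have
\begin{equation}\label{eq:drift}
q_\nu^{-r}\sum_{a\in\Sigma}q_\nu^{\theta\varphi(du(a)g)}\le C\,q_\nu^{\theta n/2-r}\,q_\nu^{\theta\varphi(g)} .
\end{equation}

\smallskip
\emph{Step 3: iteration.} Let $t$ be $\pi^{-k}$ at $\nu$ and $1$ elsewhere, with $k\geq0$. Write $a\in\OO_\nu^r$ as
\[
a=a_0+a_1\pi+\dots+a_{2k-1}\pi^{2k-1}+a'\pi^{2k},\qquad a_j\in\Sigma,\quad a'\in\OO_\nu^r .
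\]
The relation $du(\pi b)=u(b)d$ gives, for any $\alpha\in\Ad^r$,
\[
g(t,\alpha+a)=\pi^kd^{2k}u(a)\,g(1,\alpha)=\pi^k\,u(a')\cdot du(a_{2k-1})\cdots du(a_0)\cdot g(1,\alpha).
\]
The factor $\pi^ku(a')$ does not affect $\varphi$. For Haar measure of mass $1$ on $\OO_\nu^r$, the digits $a_j$ are independent and uniformly distributed. Applying \eqref{eq:drift} $2k$ times, we find
\[
\int_{\OO_\nu^r}m(t,\alpha+a)^\theta\,da\le\bigl(Cq_\nu^{\theta n/2-r}\bigr)^{2k}q_\nu^{\theta\varphi(g(1,\alpha))}\le|t|^{\theta n-2r+\varepsilon}\,q_\nu^{\theta\varphi(g(1,\alpha))}.
\]
The last factor is bounded as $\alpha$ runs over a compact fundamental domain for $K^r$. Integrating over $\alpha$ and using translation invariance, we obtain the proposition for these $t$.

\smallskip
\emph{Step 4: general $t$.} The group $\Ad^\times/K^\times\hO^\times\pi^{\mathbb Z}$ is finite. So every $t$ with $|t|\geq1$ can be written as $cs\pi^{-k}$, with $c\in K^\times$, $k\geq0$ and $s$ in a fixed compact set of ideles. The factor $s$ changes $m(t,\alpha)$ and $|t|$ by bounded factors. For the factor $c$, we have
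\[
g(ct,\alpha)(x,y)=g(t,c^2\alpha)(x/c,cy),
\]
so $m(ct,\alpha)=m(t,c^2\alpha)$. Multiplication by $c^2$ preserves the measure on $(\Ad/K)^r$, and the result follows from Step 3.
\end{proof}

\subsection{Major and minor arcs}
Fix a test function $\Phi$ on $\Ad^n$, and put
\[
S(t,\alpha)=\sum_{x\in K^n}\Phi(x/t)\,\psi(Q_\alpha(x)),\qquad G(\beta)=\int_{\Ad^n}\Phi(z)\,\psi(Q_\beta(z))\,dz .
\]
For $\beta\in\Ad^r$ let $\langle\beta\rangle=\prod_\nu\max(1,\|\beta_\nu\|_\nu)$. The \emph{major arcs} $\mfM(R)\subset(\Ad/K)^r$ are the image of $\{\beta:\langle\beta\rangle\le R\}$ under $\beta\mapsto\beta/t^2$.

\begin{lem}\label{lem:weyl}
$|S(t,\alpha)|^2\ll|t|^n\,m(t,\alpha)$.
\end{lem}

\begin{proof}
The function $\Psi(w,\eta)=\int\Phi(z+w)\overline{\Phi(z)}\,\psi(z\cdot\eta)\,dz$ on $\Ad^{2n}$ is bounded and has compact support. By \eqref{eq:poisson},
\begin{align*}
|S(t,\alpha)|^2&=\sum_{h\in K^n}\psi(Q_\alpha(h))\sum_{x\in K^n}\Phi\Bigl(\frac{x+h}{t}\Bigr)\overline{\Phi\Bigl(\frac xt\Bigr)}\,\psi(x\cdot M_\alpha h)\\
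&=|t|^n\sum_{h,y\in K^n}\psi(Q_\alpha(h))\,\Psi\bigl(g(t,\alpha)(h,y)\bigr).
\end{align*}
Now apply Lemma \ref{lem:points}.
\end{proof}

\begin{lem}\label{lem:inverse}
If $1\le R\le|t|$ and $\alpha\notin\mfM(R)$, then $m(t,\alpha)\ll|t|^n/R$.
\end{lem}

\begin{proof}
Write $g=g(t,\alpha)$. Let $W\subset K^n\oplus K^n$ have dimension $i$, and let its first projection have dimension $j$. Choose a basis of $W$ whose last $i-j$ vectors lie in $0\oplus K^n$. After applying $g$, some block triangular $i\times i$ minor equals $ct^{i-2j}$ with $c\in K^\times$. Hence $H(g,W)\geq|t|^{i-2j}$. This gives $H(g,W)^{-1}\le|t|^{n-1}\le|t|^n/R$, unless $i=j=n$.

In the remaining case $W=\{(x,-Nx):x\in K^n\}$ for a matrix $N$ over $K$. Up to sign, the maximal minors then include $t^{-n}$ and the entries of $t^{-n}\cdot t^2(M_\alpha-N)$. Choose, once and for all, a $K$-linear map $\ell$ from $n\times n$ matrices to $K^r$ with $\ell(M_a)=a$ for all $a$. Put
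\[
\beta=\ell\bigl(t^2(M_\alpha-N)\bigr)=t^2\bigl(\alpha-\ell(N)\bigr).
\]
Then
\[
H(g,W)\geq|t|^{-n}\prod_\nu\max\bigl(1,\|t^2(M_\alpha-N)\|_\nu\bigr)\gg|t|^{-n}\langle\beta\rangle .
\]
Since $\alpha\equiv\beta/t^2$ modulo $K^r$ and $\alpha\notin\mfM(R)$, we have $\langle\beta\rangle>R$.
\end{proof}

\begin{lem}\label{lem:major}
There is a constant $0<c_0<1$ such that, on the set $\langle\beta\rangle\le c_0|t|$, the map $\beta\mapsto\beta/t^2\in(\Ad/K)^r$ is injective and
\[
S(t,\beta/t^2)=|t|^n\,G(\beta).
\]
\end{lem}

\begin{proof}
If $\beta-\beta'=t^2a$ with $0\neq a\in K^r$, then the product formula gives $|t|^2\le\langle\beta\rangle\langle\beta'\rangle$. This proves injectivity.

Let $f(z)=\Phi(z)\psi(Q_\beta(z))$. Choose an idele $\lambda$ with $|\lambda_\nu|_\nu=\max(1,\|\beta_\nu\|_\nu)$ for all $\nu$, so that $\lambda^{-1}$ and $\beta/\lambda$ are integral. For an idele $s$ and $w\in\hO^n$,
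\[
Q_\beta(z+\lambda^{-1}sw)-Q_\beta(z)=s\,z\cdot M_{\beta/\lambda}w+\lambda^{-1}s^2Q_{\beta/\lambda}(w).
\]
Hence there is an $s$, independent of $\beta$, such that $f$ is invariant under $\lambda^{-1}s\hO^n$. It follows that $\hat f$ is supported in $\lambda s'\hO^n$ for a fixed idele $s'$. If $\hat f(ty)\ne0$ for some nonzero $y\in K^n$, then $|t|\le|s'|\langle\beta\rangle$ by the product formula. So for $c_0$ small, only $y=0$ contributes to \eqref{eq:poisson}.
\end{proof}

\begin{prop}\label{prop:asymptotic}
The function $G$ is integrable on $\Ad^r$, so that
\[
\sigma(\Phi,c)=\int_{\Ad^r}G(\beta)\,\psi(-\beta\cdot c)\,d\beta
\]
is a continuous function of $c\in\Ad^r$. Let $0<\delta<\frac12-\theta$. Then, uniformly for $|t|\geq1$ and $b\in K^r$,
\[
\sum_{\substack{x\in K^n\\ Q(x)=b}}\Phi(x/t)=|t|^{n-2r}\Bigl(\sigma(\Phi,b/t^2)+O(|t|^{-\delta})\Bigr).
\]
\end{prop}

\begin{proof}
Put $\varepsilon=\frac12-\theta-\delta$. For $1\le R\le|t|$, Lemmas \ref{lem:weyl} and \ref{lem:inverse} and Proposition \ref{prop:moment} give
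\begin{equation}\label{eq:minor}
\begin{aligned}
\int_{\alpha\notin\mfM(R)}|S(t,\alpha)|\,d\alpha&\ll|t|^{n/2}\Bigl(\frac{|t|^n}{R}\Bigr)^{\frac12-\theta}\int_{(\Ad/K)^r} m(t,\alpha)^\theta\,d\alpha\\
&\ll|t|^{n-2r+\varepsilon}R^{-(\frac12-\theta)}.
\end{aligned}
\end{equation}
Given $R\geq1$, choose $t$ with $2R\le c_0|t|\ll R$. The substitution $\alpha=\beta/t^2$ has $d\alpha=|t|^{-2r}d\beta$. So Lemma \ref{lem:major} and \eqref{eq:minor} give
\[
\int_{R<\langle\beta\rangle\le2R}|G(\beta)|\,d\beta\ll R^{-\delta}.
\]
Summing over dyadic ranges, we see that $G$ is integrable and that
\begin{equation}\label{eq:tail}
\int_{\langle\beta\rangle>R}|G(\beta)|\,d\beta\ll R^{-\delta}.
\end{equation}

By orthogonality of characters, the sum in the proposition equals
\[
\int_{(\Ad/K)^r}S(t,\alpha)\,\psi(-\alpha\cdot b)\,d\alpha .
\]
It is bounded when $|t|$ is bounded, so we may assume that $R=c_0|t|\geq1$. By Lemma \ref{lem:major} and \eqref{eq:tail}, the integral over $\mfM(R)$ is $|t|^{n-2r}(\sigma(\Phi,b/t^2)+O(|t|^{-\delta}))$. By \eqref{eq:minor}, the rest is $O(|t|^{n-2r-\delta})$.
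\end{proof}

\subsection{Positivity of the main term}

\begin{lem}\label{lem:positive}
Let $\Phi=\prod_\nu\Phi_\nu$, where each $\Phi_\nu$ is the indicator function of a compact open set, equal to $\OO_\nu^n$ for almost all $\nu$. Let $c\in\Ad^r$. Suppose that for every $\nu$ there is a nonsingular $z_\nu\in K_\nu^n$ with $Q(z_\nu)=c_\nu$ and $\Phi_\nu(z_\nu)=1$. Then $\sigma(\Phi,c)>0$.
\end{lem}

\begin{proof}
Give each $\OO_\nu$ volume $1$, and let $G_\nu$ and $\sigma_\nu$ be the local analogues of $G$ and $\sigma$. Up to a positive constant, $G=\prod G_\nu$. We have $G_\nu(0)>0$ for all $\nu$, and $G_\nu=1$ on $\OO_\nu^r$ for almost all $\nu$. Since $G$ is integrable, each $G_\nu$ is integrable, and the numbers
\[
\epsilon_\nu=\int_{\beta\notin\OO_\nu^r}|G_\nu(\beta)|\,d\beta
\]
have a finite sum. For almost all $\nu$ we have $|\sigma_\nu(c_\nu)-1|\le\epsilon_\nu$. So $\sigma(\Phi,c)$ is a positive multiple of the absolutely convergent product $\prod\sigma_\nu(c_\nu)$.

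By Fourier inversion, $\sigma_\nu$ is a positive multiple of a continuous density for the image of the measure $\Phi_\nu\,dz$ under $Q$. By the implicit function theorem at $z_\nu$, this image dominates a positive multiple of Haar measure near $c_\nu$. Hence every factor $\sigma_\nu(c_\nu)$ is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wa}]
By Lemma \ref{lem:smooth}, the equations $Q$ of $X$ satisfy \eqref{eq:R}. Since $n>4r$, they have a nontrivial zero $z\in K^n$ by the Tsen--Lang theorem. Every nontrivial zero is nonsingular, because $X$ is smooth.

Let $S$ be a nonempty finite set of places. For $\nu\in S$, let $[z_\nu]\in X(K_\nu)$ and let $V_\nu$ be a neighborhood of $[z_\nu]$ in $\PP^{n-1}(K_\nu)$. Let $\Phi_\nu$ be the indicator function of a compact open neighborhood of $z_\nu$ in $K_\nu^n\setminus\{0\}$ which maps into $V_\nu$. For $\nu\notin S$, let $\Phi_\nu$ be the indicator function of $\OO_\nu^n$, which contains a nonzero multiple of $z$.

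By Lemma \ref{lem:positive}, $\sigma(\Phi,0)>0$. By Proposition \ref{prop:asymptotic}, for $|t|$ large there is $x\in K^n$ with $Q(x)=0$ and $\Phi(x/t)=1$. The point $[x]\in X(K)$ lies in $V_\nu$ for every $\nu\in S$.
\end{proof}

\section{Proof of Theorem \ref{thm:count}}\label{sec:count}

Let $\Phi$ be the indicator function of $\hO^n$, and put $\sigma_X=\sigma(\Phi,0)$. As in the proof of Theorem \ref{thm:wa}, Lemma \ref{lem:positive} shows that $\sigma_X>0$. Fix $0<\delta<\frac12-\theta$.

For a divisor $D$ on $B$, let $N(D)$ be the number of nonzero $x\in H^0(B,\OO(D))^n$ with $Q(x)=0$. We have $H^0(B,\OO(D))=K\cap t\hO$ for an idele $t$ with $|t|=q^{\deg D}$. So Proposition \ref{prop:asymptotic} gives
\begin{equation}\label{eq:ND}
N(D)=\sigma_X\,q^{(n-2r)\deg D}+O\bigl(q^{(n-2r-\delta)\deg D}\bigr)
\end{equation}
when $\deg D\geq0$. The formula also holds when $\deg D<0$, since then $N(D)=0$ and the error term dominates the main term.

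Let $N^*(D)$ count those $x$ whose coordinates have no common zero as sections of $\OO(D)$. M\"obius inversion over effective divisors gives
\[
N^*(D)=\sum_{D'\geq0}\mu(D')\,N(D-D').
\]
Since $n-2r-\delta>1$, we may sum \eqref{eq:ND} over $D'$. For $\deg D=e$ this yields
\[
N^*(D)=\frac{\sigma_X}{\zeta_B(n-2r)}\,q^{(n-2r)e}+O\bigl(q^{(n-2r-\delta)e}\bigr).
\]
A point of height $q^e$ determines one of the $h_B$ divisor classes of degree $e$. For $D$ in that class, the point is counted exactly $q-1$ times by $N^*(D)$. Summing over the classes proves the theorem. \qed

\section{Proof of Theorem \ref{thm:general}}

For (1), suppose that $Q$ has a nonsingular zero over every $K_\nu$. At each place we may scale this zero into $\OO_\nu^n$. The proof of Theorem \ref{thm:wa} then applies, with these local zeros in place of $z$. If the neighborhoods $V_\nu$ are small enough, the rational point obtained is nonsingular.

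For (2), let $z_{\nu_0}$ be a nonsingular zero of $Q$ over $K_{\nu_0}$. Take a basic adelic neighborhood $\prod_{\nu\neq\nu_0}V_\nu$ of $(z_\nu)_{\nu\neq\nu_0}$, with each $V_\nu$ compact open and $V_\nu=\OO_\nu^n$ for almost all $\nu$. Let $V_{\nu_0}$ be a compact open neighborhood of $z_{\nu_0}$, and let $\Phi$ be the indicator function of $\prod_\nu V_\nu$. Define $c\in\Ad^r$ by $c_{\nu_0}=0$ and $c_\nu=b$ for $\nu\ne\nu_0$. Lemma \ref{lem:positive} gives $\sigma(\Phi,c)>0$.

Let $t$ run over ideles equal to $1$ away from $\nu_0$, with $|t|\to\infty$. Then $b/t^2$ tends to $c$, so $\sigma(\Phi,b/t^2)$ tends to $\sigma(\Phi,c)$. By Proposition \ref{prop:asymptotic}, for $|t|$ large there is $x\in K^n$ with $Q(x)=b$ and $\Phi(x/t)=1$. This $x$ lies in $V_\nu$ for all $\nu\neq\nu_0$. \qed

\begin{thebibliography}{BGHM22}

\bibitem[BQ12]{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on finite volume homogeneous spaces}, Invent. Math. 187 (2012).

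\bibitem[Bir62]{Birch} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A 265 (1962).

\bibitem[BGHM22]{BGHM} P. Buterus, F. G\"otze, T. Hille and G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. 227 (2022).

\bibitem[EM04]{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.

\bibitem[EMM98]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem[FR04]{FR} M. Fortin and C. Reutenauer, \emph{Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin. 52 (2004).

\bibitem[HL26]{HL} M. Hase-Liu, \emph{Birch's theorem over function fields with quadratically many variables}, arXiv:2608.27285.

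\bibitem[Igu78]{Igusa} J.-I. Igusa, \emph{Lectures on forms of higher degree}, Tata Institute of Fundamental Research, 1978.

\bibitem[Lan52]{Lang} S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. 55 (1952).

\bibitem[Lee11]{Lee} S. A. Lee, \emph{Birch's theorem in function fields}, arXiv:1109.4953.

\bibitem[RM18]{RM} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. 213 (2018).

\bibitem[Tia17]{Tian} Z. Tian, \emph{Hasse principle for three classes of varieties over global function fields}, Duke Math. J. 166 (2017).

\bibitem[TZ15]{TZ} Z. Tian and L. Zhang, \emph{Weak approximation for cubic hypersurfaces and degree $4$ del Pezzo surfaces}, arXiv:1511.08156.

\bibitem[Vis23]{Vishe} P. Vishe, \emph{Rational points on complete intersections over $\FF_q(t)$}, Proc. Lond. Math. Soc. 126 (2023).

\end{thebibliography}

\end{document}
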